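\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\def\Z{\mathbb Z}
\def\R{\mathbb R}
\def\T{\mathbb T}
\def\E{\mathbb E}
\def\PP{\mathbb P}
\def\bH{\mathbf H}
\def\bI{\mathbf I}
\def\ba{\mathbf a}
\def\bb{\mathbf b}
\def\cI{\mathcal I}
\def\cM{\mathcal M}
\def\cS{\mathcal S}
\def\cU{\mathcal U}
\def\1{\mathbf 1}
\def\eps{\varepsilon}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\theoremstyle{remark}
\newtheorem*{Rem}{Remark}

\begin{document}
\title[The M\"obius exponential sum in short intervals]{On the $L_1$ norm of the M\"obius exponential sum in short intervals}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{M\"obius function, Liouville function, $L_1$ norm, exponential sum, short intervals}

\begin{abstract}
We prove lower bounds for the $L_1$ norm of exponential sums with M\"obius or Liouville coefficients over short intervals. For every large $N$ and $N^{1/2+\eps}\le H\le N$ we obtain
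$$
\int_{\T}\Big|\sum_{|n-N|<H}\mu(n)e(n\alpha)\Big|\,d\alpha\gg \frac{H^{1-\eps}}{\sqrt N}.
$$
This improves Sun's bound $H^{1/6}$ for $H=N^\theta$ with $\theta>3/5$. For any $\theta>0$ and almost all $N$ we obtain the bound $H^{1/2-\eps}$, in which the exponent $1/2$ is optimal.
\end{abstract}
\maketitle

\section{Introduction}\label{intro}

Throughout, $f$ is either the M\"obius function $\mu$ or the Liouville function $\lambda$. We write $e(x)=e^{2\pi ix}$, $\T=\R/\Z$ and
$$
\cI_f(N,H)=\int_{\T}\Big|\sum_{|n-N|<H}f(n)e(n\alpha)\Big|\,d\alpha .
$$
Parseval's identity gives $\cI_f(N,H)\ll H^{1/2}$, and one expects this to be close to the truth.

In 2001 Balog and Ruzsa \cite{BR01} deduced $\cI_\mu(N,N)\gg N^{1/6}$ from their theorem on $r$-free numbers. Pandey and Radziwi\l\l\ \cite{PR26} obtained $N^{1/4-\eps}$ for both functions. For $\lambda$, Li, Sun and Wang \cite{LSW26} removed the $\eps$, and with Krause \cite{KLSW26} they reached $N^{1/3-\eps}$ for an unbounded sequence of $N$. In short intervals the exponent has remained $1/6$.

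\begin{theorem}[Sun \cite{S23}]\label{sun}
If $\eps>0$, $N$ is large and $N^{9/17+\eps}\le H\le N$, then $\cI_\mu(N,H)\gg H^{1/6}$.
\end{theorem}

Doyle \cite{D26} has since replaced $9/17$ by $0.49685$. Both proofs use only the values of $\mu^2$, so they say nothing about $\lambda$. By using the signs of $f$, we prove the following two results.

\begin{theorem}\label{all}
Let $\eps>0$, let $N$ be large and let $N^{1/2+\eps}\le H\le N$. Then
$$
\cI_f(N,H)\gg H^{1-\eps}N^{-1/2}.
$$
\end{theorem}

\begin{theorem}\label{almost}
Let $0<\theta<1$, $0<\eps<1/2$ and $X^\theta\le H\le X$. For all but $O_{\theta,\eps}(XH^{-\eps/3})$ integers $N\in[X,2X]$ we have
$$
\cI_f(N,H)\ge H^{1/2-\eps}.
$$
\end{theorem}

\begin{Rem}
For $H=N^\theta$, the bound of Theorem \ref{all} exceeds $H^{1/6}$ when $\theta>3/5$, exceeds $H^{1/4}$ when $\theta>2/3$, and exceeds $H^{1/3}$ when $\theta>3/4$. At $\theta=1$ it has the optimal exponent. For an individual interval with $\theta\le3/5$ we do not improve Theorem \ref{sun}.

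The natural conjecture is that Theorem \ref{almost} has no exceptions for large $X$. We do not prove this, and for $\lambda$ Theorem \ref{all} stops at a familiar obstacle. Suppose that $\lambda$ changes sign $s$ times in the interval, and let $S$ be the exponential sum. By Parseval's identity, $\int_\T|S(\alpha)|^2|1-e(r\alpha)|^2d\alpha\ll r(s+1)$ for integers $r\ge1$. Applying the Cauchy--Schwarz inequality on the ranges $1/(4r)\le\|\alpha\|\le1/(2r)$ gives $\cI_\lambda(N,H)\ll\sqrt{s+1}\log H$. A bound $HN^{-1/2+c}$ with $c>0$, valid for all $H$, would therefore force a sign change of $\lambda$ in every interval of length $N^{1/2-c/2}$. As far as we know, this is open even under the Riemann hypothesis.
\end{Rem}

Both theorems come from the next statement.

\begin{theorem}\label{local}
Let $0<\theta,\eps<1$. There is $\kappa>0$ with the following property. Let $X$ be large, let $X^\theta\le h\le X$, and put $W(u)=(e^u,e^u(1+h/X)]$. For all $u\in[\log X,\log 2X]$ outside a set of measure at most $X^{-\kappa}$, the inequality
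$$
\int_\T\Big|\sum_{\substack{n\in I\\ (n,d)=1}}f(n)e(n\alpha)\Big|\,d\alpha\ge h^{1/2-\eps}
$$
holds for every interval $I\supset W(u)$ of length at most $24h$ and every positive integer $d\le X^2$ with $\sum_{p\mid d}1/p\le1/10$.
\end{theorem}

To prove it we test $f$ against a Dirichlet convolution of many short factors, each having the sign of $\lambda$. Test functions of this shape appear in \cite{KLSW26}, where they are bounded pointwise on minor arcs. We show instead, one factor at a time, that their large values carry little $L_2$ mass. The main step is an inverse theorem (Lemma \ref{inverse}) for sets that are nearly extremal in a large sieve inequality. Its proof starts with an entropy argument. It then uses two ideas from the work on Fourier uniformity of Matom\"aki, Radziwi\l\l\ and Tao \cite{MRT20} and Walsh \cite{W23} (see also Pilatte \cite{P26}): frequencies can be lifted to higher precision by the Chinese remainder theorem, and cycles of relations between them give rational approximations. The only deep input is the recent zero-free half-plane for Dirichlet $L$-functions \cite{O26}, quoted as Lemma \ref{QRH}.

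\begin{proof}[Proof that Theorem \ref{local} implies Theorem \ref{all}]
Averaging the exponential sum over the points $(\alpha+a)/d$, $a \bmod d$, shows that
\begin{equation}\label{restrict}
\cI_f(N,H)\ge\int_\T\Big|\sum_{|dn-N|<H}f(dn)e(n\alpha)\Big|\,d\alpha .
\end{equation}
For squarefree $d$ we have $\mu(dn)=\pm\mu(n)\1_{(n,d)=1}$ and $\lambda(dn)=\pm\lambda(n)$, with signs independent of $n$. So the right-hand side has the form treated in Theorem \ref{local}.

Let $D=D_0N/H$ with $D_0$ a large constant. Among the $d\in[D,3D/2]$ congruent to $1$ modulo $\prod_{p\le100}p$, the proportion that are not squarefree and the mean of $\sum_{p\mid d}1/p$ are both less than $1/100$. Hence $\gg D$ of these $d$ are squarefree and satisfy $\sum_{p\mid d}1/p\le1/10$.

Put $X=N/(2D)\asymp H$ and $h=XH/(2N)\asymp H^2/N$. Then $X^\eps\le h\le X$ and $d\le X^2$. The intervals $(\log\frac N{d+1},\log\frac Nd]$ belonging to our $d$ are disjoint subsets of $[\log X,\log2X]$ of total length $\gg1$. One of them therefore contains a point $u$ that is not exceptional in Theorem \ref{local}. The interval $\{x:|dx-N|<H\}$ contains $W(u)$ and has length at most $8h$. Thus \eqref{restrict} gives $\cI_f(N,H)\ge h^{1/2-\eps}\gg H^{1-\eps}N^{-1/2}$.
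\end{proof}

Section \ref{aux} constructs the short factors and records the large sieve and entropy inequalities that we need. Section \ref{key} contains the inverse theorem and the resulting large values estimate. Theorems \ref{local} and \ref{almost} are proved in Sections \ref{pflocal} and \ref{pfalmost}. Implied constants may depend on all fixed parameters, including the exponents in bounds of the form $M^{O(1)}$.

\section{Some auxiliary lemmata}\label{aux}

\begin{lemma}\label{QRH}
No Dirichlet $L$-function, including $\zeta(s)$, has a zero with $\Re s>7/8$.
\end{lemma}
\begin{proof}
This is the main theorem of \cite{O26}; see also \cite[Corollary 14.1]{L26}.
\end{proof}

Any fixed half-plane $\Re s>1-c$ would serve, after changing some numerical constants, including the exponent $\eps/3$ in Theorem \ref{almost}.

Let $w$ be a fixed smooth function with compact support in $(0,\infty)$, and let $\tilde w(s)=\int_0^\infty w(x)x^{s-1}dx$. By Lemma \ref{QRH} and the explicit formula, for $Y\ge2$, $t\in\R$ and any character $\chi$ modulo $q$,
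\begin{equation}\label{primes}
\sum_p(\log p)\chi(p)p^{it}w(p/Y)=\1_{\chi=\chi_0}\tilde w(1+it)Y^{1+it}+O\big(Y^{7/8}\log(q(2+|t|))\big).
\end{equation}

Let $M$ be large, and let $\cM$ be the set of integers in $[M,4M]$ with no prime factor below $\sqrt M$. Then $|\cM|\le M$. An integer $r$ with $0<|r|\le M^{O(1)}$ has $O(1)$ prime factors that are at least $\sqrt M$, so
\begin{equation}\label{div}
\#\{m\in\cM:m\mid r\}\ll1,\qquad \#\{m\in\cM:(m,r)>1\}\ll\sqrt M .
\end{equation}

\begin{lemma}\label{weights}
There is $c:\cM\to[-1,1]$ such that $\lambda(m)c(m)\ge0$, $\sum_m|c(m)|\gg M/\log^2M$, and
$$
\sum_{m\in\cM}c(m)\chi(m)m^{it}\ll M^{15/16}
$$
for all characters $\chi$ modulo $q$, whenever $q,|t|\le\exp(\log^2M)$.
\end{lemma}
\begin{proof}
Fix a non-zero smooth $w$ supported in $[1,2]$ with $0\le w\le1$. Put $w_2(x)=\int w(y)w(x/y)\,dy/y$, so that $\tilde w_2=\tilde w^2$. Define $c$ by
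$$
c(m)\log^2M=\sum_{p_1p_2=m}\ \prod_{i=1}^2(\log p_i)\,w\Big(\frac{p_i}{\sqrt M}\Big)-\1_{m\text{ prime}}(\log m)\,w_2\Big(\frac mM\Big).
$$
The claims on the sign and size of $c$ follow from the definition and the prime number theorem. For the last claim apply \eqref{primes} to $w$ with $Y=\sqrt M$ and to $w_2$ with $Y=M$. The main terms cancel.
\end{proof}

We work on $Z=\R\times\T$ with Lebesgue measure $|\cdot|$. The second coordinate of a point is its \emph{frequency}, and the \emph{fibres} of $E\subset Z$ are the sets $\{\alpha:(u,\alpha)\in E\}$. Positive integers act on $Z$ by the commuting measure-preserving maps
$$
m(u,\alpha)=(u-\log m,\,m\alpha).
$$
Define
$$
U_m\psi(z)=\psi(mz),\qquad T_m\psi(y)=\frac1m\sum_{mz=y}\psi(z),\qquad \cU=\sum_{m\in\cM}c(m)U_m .
$$
The operator $T_m$ is the adjoint of $U_m$.

A function on $Z$ with bounded support is a \emph{step function of order $D$} if it is constant on each rectangle $[u,u')\times[\alpha,\alpha')$ of a grid that cuts $\R$ at no more than $D$ points and cuts $\T$ at the fractions with denominator at most $D$. It is \emph{tame} if $D=M^{O(1)}$. A \emph{step set} is a set whose indicator is a step function. The operator $T_m$ preserves the order, and $U_m$ multiplies it by at most $m$. A pointwise combination of $r$ step functions of order $D$ has order $rD$.

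\begin{lemma}\label{sieve}
Let $\psi$ be tame. If the fibres of its support have measure at most $M^{-1}$, then
\begin{equation}\label{ls1}
\sum_{m\in\cM}\|T_m\psi\|_2^2\ll\|\psi\|_2^2 .
\end{equation}
If they have measure at most $M^{-2}$, then
\begin{equation}\label{ls2}
\Big\|\sum_{m\in\cM}U_m|\psi|\Big\|_2^2\ll M\|\psi\|_2^2 .
\end{equation}
\end{lemma}
\begin{proof}
Let $\psi$ have order $D$, fix $u$ and put $\phi=\psi(u,\cdot)$. The Fourier coefficients of $T_m\psi(u-\log m,\cdot)$ are $\hat\phi(mr)$, $r\in\Z$. So for \eqref{ls1} it suffices to show that
$$
\sum_{r\in\Z}|\hat\phi(r)|^2\,\#\{m\in\cM:m\mid r\}\ll\|\phi\|_2^2 .
$$
For $r=0$ use $|\hat\phi(0)|^2\le\|\phi\|_2^2/M$. For $0<|r|\le MD^6$ use \eqref{div}. The grid has at most $D^2$ arcs, each of length at least $D^{-2}$. Hence $\phi$ has total variation $O(D^3\|\phi\|_2)$, and the bound $\hat\phi(r)\ll D^3\|\phi\|_2/|r|$ handles the remaining $r$.

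For \eqref{ls2}, apply \eqref{ls1} to $\Psi=\sum_mU_m|\psi|$. This gives
$$
\|\Psi\|_2^2=\sum_m\langle T_m\Psi,|\psi|\rangle\ll M^{1/2}\|\Psi\|_2\|\psi\|_2 .\qedhere
$$
\end{proof}

We write $\bH(\cdot\mid\cdot)$ and $\bI(\cdot\,;\cdot\mid\cdot)$ for conditional Shannon entropy and mutual information. Every conditioning below leaves finitely many possibilities. The conditional probabilities are computed from step densities, so they are defined everywhere on the support.

An \emph{arrow} is a random pair $(z,m)\in Z\times\cM$ whose density $\rho(\cdot,m)$ is tame for each $m$, and for which $z$ lies in a set with fibres of measure at most $M^{-1}$. Its \emph{defect} is
$$
\Delta(z,m)=2\log M-\bH(z,m\mid z)-\bH(z,m\mid mz).
$$

\begin{lemma}\label{defect}
Every arrow satisfies $\Delta(z,m)\ge\log M-\bH(m\mid mz)-O(1)$. In particular $\Delta(z,m)\ge-O(1)$.
\end{lemma}
\begin{proof}
Put $\rho_0=\sum_m\rho(\cdot,m)$ and $\rho_m=T_m\rho(\cdot,m)$, so that $\int\rho_0=\sum_m\int\rho_m=1$. By Jensen's inequality, the Cauchy--Schwarz inequality and \eqref{ls1},
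\begin{align*}
\bH(m\mid z)+\bH(z\mid mz,m)&=2\,\E\log\frac{\sqrt{m\rho_0(z)\rho_m(mz)}}{\rho(z,m)}\\
&\le2\log\sum_m\sqrt m\,\langle T_m\sqrt{\rho_0},\sqrt{\rho_m}\rangle\le\log M+O(1).
\end{align*}
Now use $\bH(z,m\mid mz)=\bH(m\mid mz)+\bH(z\mid mz,m)$.
\end{proof}

We shall pass from entropy to pointwise bounds as follows. If $\xi>0$ is a random variable with $\E(1/\xi)\ll1$, then $\log^+\xi\le\log\xi+1/\xi$ and Markov's inequality give
\begin{equation}\label{markov}
\PP(\xi>M^\eta)\le\frac{\E\log\xi+O(1)}{\eta\log M}\qquad(\eta>0).
\end{equation}

\begin{lemma}\label{prune}
Consider a random edge of a bipartite graph with finite degrees. Any set of edges of probability at least $1/2$ has a non-empty subset whose conditional probability at each of its vertices is at least $1/6$.
\end{lemma}
\begin{proof}
In successive rounds, find the vertices at which the remaining edges have conditional probability below $1/6$, and delete those edges. A vertex causes a deletion at most once, so each side of the graph removes probability at most $1/6$ in total. Hence some edges survive all rounds. They have the required property because the set of edges remaining at any given vertex eventually stops changing.
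\end{proof}

\section{Key lemmas}\label{key}

\begin{lemma}\label{inverse}
Let $0<\delta<1/2$ and $K\ge1$. There is $C=C(\delta,K)$, and for each integer $R\ge1$ there is $\gamma>0$, such that the following holds for large $M$. Let $A,B$ be non-empty step sets of order $M^K$, where the fibres of $B$ have measure at most $M^{-5}$. Put $\nu(z)=\#\{m\in\cM:mz\in B\}$, and suppose that
$$
k\ge M^{1/2+\delta},\qquad k\le\nu(z)<2k\quad(z\in A),\qquad k^2|A|\ge M^{1-\gamma}|B|.
$$
Then $k\ge M^{0.99}$. Moreover, there is a point $\zeta=(u_0,a/q+\beta)$, with $q\le M^C$ and $|\beta|\le M^{C-R}$, such that $n\zeta\in A$ for at least $M^{R-0.01}$ integers $n\in[M^R,(4M)^R]$ coprime to $q$.
\end{lemma}

\begin{proof}
Put
$$
j_0=\Big\lceil\frac{3K+1}\delta\Big\rceil,\quad L=4j_0+2,\quad C=2j_0+1,\quad \eta=\min\Big(\frac\delta3,\frac1{400R}\Big).
$$
We take $\omega>0$ small in terms of $\eta$ and $L$, then an integer $r_0$ large in terms of $\omega$, and finally $\gamma$ small in terms of all these. Note that $k\le M$. The fibres of $A$ have measure at most $M^{-4}$, and those of $\bigcup_{m\in\cM}mA$ have measure at most $4M^{-2}$.

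\medskip
\emph{Step 1: four nearly independent arrows.}
By a \emph{square} we mean a random triple $(z,s,t)\in A\times\cM^2$ with tame density such that $z$ is uniform on $A$, $s$ is uniform among the $\nu(z)$ elements with $sz\in B$, and
\begin{equation}\label{spread}
\PP(t=m\mid z,s)\le1/k\qquad(m\in\cM).
\end{equation}
By \eqref{div} and \eqref{spread},
\begin{equation}\label{st}
\PP\big((s,t)>1\big)\ll M^{-\delta}.
\end{equation}
A square gives four arrows
$$
e_1=(z,s),\quad e_2=(z,t),\quad e_3=(tz,s),\quad e_4=(sz,t),
$$
with defects $\Delta_1,\dots,\Delta_4$. At its corners we put
\begin{align*}
I_0&=\bI(e_1;e_2\mid z),& I_s&=\bI(e_1;e_4\mid sz),\\
I_t&=\bI(e_2;e_3\mid tz),& I_{st}&=\bI(e_3;e_4\mid stz).
\end{align*}
We claim that
\begin{align}
\Delta_2+\Delta_3+2I_t&=\Delta_1+\Delta_4+2I_s,\label{id1}\\
\Delta_3+\Delta_4+2I_{st}&=\Delta_1+\Delta_2+2I_0+O(1),\label{id2}\\
I_s-I_0&=\bH(t\mid sz)-\bH(t\mid z).\label{id3}
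\end{align}
Write $[\xi]=\bH(z,s,t\mid\xi)$. By the chain rule, an arrow $e$ with endpoints $v,v'$ has defect $2\log M-[v]-[v']+2[e]$. Two arrows $e,e'$ meeting at $v$ satisfy $\bI(e;e'\mid v)=[v]-[e]-[e']+[e,e']$. The last term vanishes except at $v=stz$, where $0\le[e_3,e_4]\le\E\log\gcd(s,t)\ll1$ by \eqref{st}. So both sides of \eqref{id1} equal $4\log M-[z]-[stz]$, and both sides of \eqref{id2} equal $4\log M-[sz]-[tz]+O(1)$. Finally, \eqref{id3} holds because $I_s=\bH(t\mid sz)-\bH(t\mid z,s)$ and $I_0=\bH(t\mid z)-\bH(t\mid z,s)$.

The law of $e_1$ is the same in all squares, and $\bH(e_1\mid z)\ge\log k$. Let $\rho'$ be the density of $sz$. It is supported in $B$, so $\E\log\rho'(sz)\ge-\log|B|$. The conditional probability of $e_1$ given $sz$ is at most $(Mk|A|\rho'(sz))^{-1}$. Hence $\bH(e_1\mid sz)\ge\log(Mk|A|/|B|)$, and
$$
\Delta_1\le\gamma\log M .
$$

We now define squares $\sigma_1,\dots,\sigma_{2r_0+1}$. In $\sigma_1$, let $t$ be an independent copy of $s$ given $z$. For $r\ge2$, given $(z,s)$, draw $t$ from its conditional law in $\sigma_{r-1}$ given $sz$ if $r$ is even, and given $z$ if $r$ is odd. Tameness and \eqref{spread} are preserved. For even $r$ we have $I_s=0$, and $e_4$ has the same law as in $\sigma_{r-1}$. For odd $r$ we have $I_0=0$, and if $r>1$ then $e_2$ has the same law as in $\sigma_{r-1}$.

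Put $\tau=2\gamma\log M$. By Lemma \ref{defect}, \eqref{id2} gives $\Delta_4\le\Delta_2+\tau$ for odd $r$, and \eqref{id1} gives $\Delta_2\le\Delta_4+\tau$ for even $r$. By induction, $\Delta_2\le r\tau$ for odd $r$. For such $r$, writing $\bH_r$ for entropy in $\sigma_r$, we also get from \eqref{id3} that
$$
\bH_{r+2}(t\mid z)=\bH_{r+1}(t\mid z)\ge\bH_{r+1}(t\mid sz)=\bH_r(t\mid sz)=\bH_r(t\mid z)+I_s(\sigma_r).
$$
These entropies lie in $[0,\log M]$, so some odd $r<2r_0$ has $I_s(\sigma_r)\le(\log M)/r_0$. Fix this square. By \eqref{id2}, then \eqref{id1}, and our choice of constants,
\begin{equation}\label{small}
\Delta_2,\ \Delta_3,\ I_t,\ I_{st}\le\omega\log M .
\end{equation}

\medskip
\emph{Step 2: a graph with large degrees.}
Write $y=tz$. Given $e_3=(y,s)$, take $L$ independent samples $(z_i,t_i)$ of $e_2$. Thus $t_iz_i=y$, and each $(z_i,s,t_i)$ has the law of our square. Put
$$
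\ba=(z_i,t_i)_{i\le L},\qquad \bb=(sz_i,t_i)_{i\le L}.
$$
Conditional independence and subadditivity of entropy give $\bI(\ba;e_3\mid y)\le LI_t$ and $\bI(\bb;e_3\mid sy)\le LI_{st}$. Since $\ba$ determines $y$ and $\bb$ determines $sy$, \eqref{small} implies
\begin{equation}\label{liftent}
\bH(e_3\mid\ba)+\bH(e_3\mid\bb)\ge\big(2-(2L+1)\omega\big)\log M .
\end{equation}
Let $\pi_\ba$ and $\pi_\bb$ be the conditional probabilities of the observed value of $e_3$ given $\ba$ and given $\bb$. Put $\ell(z,m)=\#\{z'\in A:mz'=mz\}$ and $l=M^{(1-\delta)/2}$. We claim that with probability at least $1/2$ all of the following hold:
\begin{enumerate}
\item[(i)] $\pi_\ba\le M^\eta/k$ and $\pi_\bb\le kM^{\eta-2}$;
\item[(ii)] $s,t_1,\dots,t_L$ are pairwise coprime;
\item[(iii)] $\ell(z_1,s)\le l$, and $\ell(z_i,t_i)\le l$ for all $i$.
\end{enumerate}

Given $\ba$, the arrow $e_3$ takes at most $2k$ values, so $\E(1/\pi_\ba)\le2k$. Given $\bb$, it is determined by $(z_1,s)$, so it takes at most $4M\Phi(sz_1)$ values, where $\Phi=\sum_mT_m\1_A$. The density of $sz_1$ is at most $\Phi/(k|A|)$, and $\|\Phi\|_2^2\ll M|A|$ by \eqref{ls1}. Hence $\E(1/\pi_\bb)\ll M^2/k$. Apply \eqref{markov} to $k\pi_\ba$ and to $M^2\pi_\bb/k$, and add. By \eqref{liftent}, (i) fails with probability at most $(2L+1)\omega/\eta+o(1)$.

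Next let $\pi$ be the conditional probability of $t$ given $e_3$. Then $\E(1/\pi)\le M$, and by Lemma \ref{defect},
$$
\E\log(M\pi)\le\log M-\bH(t\mid y)+I_t\le\Delta_2+I_t+O(1).
$$
So $\PP(\pi>M^{-2/3})\le6\omega+o(1)$ by \eqref{markov}. Given $e_3$ and $t_i$, only $O(\sqrt M)$ values of $t_j$ share a factor with $t_i$. It follows that $\PP((t_i,t_j)>1)\le6\omega+o(1)$ for $i\ne j$. With \eqref{st}, this shows that (ii) fails with probability at most $6L^2\omega+o(1)$.

Finally, \eqref{ls1} gives
$$
\sum_m\int_A\ell(z,m)\,dz=\sum_mm\|T_m\1_A\|_2^2\ll M|A|.
$$
The densities of $e_1$ and $e_2$ are at most $1/(k|A|)$. So $\ell(z,s)$ and $\ell(z,t)$ have mean $O(M^{1/2-\delta})$, and (iii) fails with probability $o(1)$. This proves the claim.

Regard $(\ba,s)$ as a random edge joining the \emph{upper} vertex $\ba$ to the \emph{lower} vertex $\bb$. It determines $e_3$, so its conditional probabilities at its endpoints are at most $\pi_\ba$ and $\pi_\bb$. Lemma \ref{prune} gives a non-empty graph whose edges satisfy (i)--(iii), and in which
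\begin{equation}\label{degrees}
\deg\ba\ge\tfrac16kM^{-\eta},\qquad \deg\bb\ge\tfrac16M^{2-\eta}/k .
\end{equation}
We keep only the part of this graph belonging to one tuple $(t_1,\dots,t_L)$, and put $P=t_1\cdots t_L\ge M^L$.

By the Chinese remainder theorem, each upper vertex corresponds to a unique $v\in Z$ with $(P/t_i)v=z_i$ for all $i$. In the same way, the edge with \emph{label} $s$ at $v$ leads to the lower vertex $sv$. Since $(s,P)=1$, the point $v$ is determined by $s$, $sv$ and $z_1$. So by (iii), at most $l$ edges at a lower vertex have the same label.

\medskip
\emph{Step 3: rational approximation.}
A \emph{walk of length $j$} is a sequence of upper vertices $v_0,\dots,v_j$ and edges $(v_{i-1},s_i)$, $(v_i,s_i')$ such that $s_iv_{i-1}=s_i'v_i$ and the $2j$ labels are pairwise coprime. It satisfies
\begin{equation}\label{ends}
nv_0=n'v_j,\qquad\text{where}\quad n=s_1\cdots s_j,\quad n'=s_1'\cdots s_j'.
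\end{equation}
For fixed $j$, each pair $(n,n')$ comes from $O(1)$ sequences of labels.

From any $v_0$ there are at least $M^{(2-3\eta)j}$ walks of length $j$, even if the labels are required to be coprime to a given integer $q\le M^C$. Indeed, each step forbids $O(\sqrt M)$ labels by \eqref{div}. This excludes $O(\sqrt M)$ edges at an upper vertex and $O(M^{1-\delta/2})$ edges at a lower vertex, and both numbers are negligible compared with \eqref{degrees}.

Write an upper vertex as $v=(u+\log P,(r+x)/P)$ with $r\in\Z/P\Z$ and $0\le x<1$. Then $r\bmod t_i$ lies in the set
$$
\mathcal R_i(u,x)=\big\{r'\bmod t_i:\ (u+\log t_i,(r'+x)/t_i)\in A\big\},
$$
which has at most $l$ elements by (iii). Since $A$ has order $M^K$, the tuple $(\mathcal R_i(u,x))_{i\le L}$ takes only $O(M^{3K})$ values as $(u,x)$ varies. Therefore the frequencies of all upper vertices lie in
$$
\ll M^{3K}l^L=M^{3K+(1-\delta)(2j_0+1)}\le M^{(2-3\eta)j_0-\delta}
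$$
arcs of length $1/P$. In particular, for any $v_0$ there are $\gg M^\delta$ walks of length $j_0$ from $v_0$ whose final frequencies lie in one arc.

Two of these walks with the same labels must coincide. To see this, let $d_i\in\T$ be the difference of their $i$th frequencies. Then $d_0=0$ and $s_id_{i-1}=s_i'd_i$, so $s_1'\cdots s_i'd_i=0$. As $\|d_{j_0}\|\le1/P<1/n'$, we get $d_{j_0}=0$. Coprimality of the labels then gives $d_i=0$ for all $i$, by downward induction.

Hence two of the walks give different coprime pairs $(n,n')$ and $(m,m')$. Put $Q=(4M)^{2j_0}\le M^C$. Then $0<|nm'-mn'|\le Q$, and by \eqref{ends} the frequency $\alpha$ of $v_0$ satisfies $\|(nm'-mn')\alpha\|\le Q/P$. So for every upper vertex we may fix a representation
$$
v=(u,a/q+\beta),\qquad (a,q)=1,\quad q\le Q,\quad|\beta|\le\frac Q{qP}.
$$
Suppose that $sv=s'v'$ for two edges, where $v'=(u',a'/q'+\beta')$. Our choice of $L$ gives $8MQ^2<P$, so
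$$
\Big\|\frac{sa}q-\frac{s'a'}{q'}\Big\|\le|s\beta-s'\beta'|\le\frac{8MQ^2}{qq'P}<\frac1{qq'} .
$$
Consequently
\begin{equation}\label{exact}
sa/q\equiv s'a'/q'\pmod 1,\qquad s\beta=s'\beta'.
\end{equation}

\medskip
\emph{Step 4: the point $\zeta$.}
Choose an upper vertex $v_0=(u,a/q+\beta)$ with $q$ as large as possible. Suppose that $v$ has denominator $q$, that $(s,q)=1$, and that $sv=s'v'$. Then \eqref{exact} gives $q=q'/(q',s')$. By maximality $q'=q$ and $(s',q)=1$, so $v'$ is determined by $v$, $s$ and $s'$. The lower vertex $sv$ thus has degree at most $M$. There is such an edge at $v_0$, so \eqref{degrees} gives $k\ge M^{1-\eta}/6\ge M^{0.99}$.

It also follows that a walk of length $R$ from $v_0$ with labels coprime to $q$ is determined by its labels, and that it ends at $n\zeta'$, where
$$
\zeta'=\big(u+\log n',\ a\overline{n'}/q+\beta/n'\big),\qquad n'\overline{n'}\equiv1\pmod q .
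$$
There are at most $M^R$ values of $n'$, so one of them occurs with $\gg M^{(1-3\eta)R}$ values of $n$. For this $n'$ put $\zeta=(P/t_1)\zeta'$. Multiplication by $P/t_1$ maps upper vertices into $A$, so $n\zeta\in A$ for all these $n$. Since $3\eta R<0.01$ and $|P\beta/n'|\le M^{C-R}$, the point $\zeta$ has the required properties.
\end{proof}

Combining this with the cancellation in Lemma \ref{weights} gives our large values estimate.

\begin{lemma}\label{large}
Let $0<\delta<1/2$ and $K\ge1$. There is $0<\gamma\le0.01$ such that the following holds for large $M$. Let $G$ be a step function of order $M^K$ with $|G|\le1$, whose support $B$ has fibres of measure at most $M^{-5}$. Then
$$
\int_{|\cU G|\ge M^{1/2+\delta}}|\cU G|^2\le M^{1-\gamma}|B| .
$$
\end{lemma}

\begin{proof}
Take $C=C(\delta,K+3)$ from Lemma \ref{inverse} and $R=\lceil2C+2K+4\rceil$. Let $\gamma\le0.01$ be at most half the corresponding exponent in that lemma, and suppose that the conclusion fails.

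With $\nu$ as in Lemma \ref{inverse} we have $|\cU G|\le\nu$, and $\|\nu\|_2^2\ll M|B|$ by \eqref{ls2}. So the points with $|\cU G|<M^{-\gamma}\nu$ contribute $O(M^{1-2\gamma}|B|)$ to the integral. By dyadic subdivision there is $k\ge M^{1/2+\delta}$ for which
$$
A=\{z:\ k\le\nu(z)<2k,\ |\cU G(z)|\ge M^{-\gamma}k\}
$$
satisfies $k^2|A|\ge M^{1-2\gamma}|B|$. This is a step set of order $M^{K+3}$. Let $\zeta=(u_0,a/q+\beta)$ be given by Lemma \ref{inverse}, and put $Y=M^R$. Since $|\cU G|\ge M^{0.98}$ on $A$,
\begin{equation}\label{orbit}
\Sigma:=\sum_{\substack{Y\le n\le4^RY\\(n,q)=1}}|\cU G(n\zeta)|^2\ge YM^{1.95}.
\end{equation}

We now bound $\Sigma$ from above. For $b\in(\Z/q\Z)^\times$ and $x\in\R$, put
\begin{align*}
g(b,x)&=G(u_0-x,\ ab/q+\beta e^x)\,\1_{MY\le e^x\le4^{R+1}MY},\\
g^*(b,x)&=\sum_{(m,q)=1}c(m)\,g(mb,x+\log m).
\end{align*}
For $n$ as in \eqref{orbit} we have $\cU G(n\zeta)=g^*(n,\log n)+O(\sqrt M)$ by \eqref{div}. On the support of $g$ the quantity $\beta e^x$ is monotone and is $O(M^{C+1})$. So $g(b,\cdot)$ is piecewise constant with $O(V)$ jumps, where $V=M^{2K+C+1}$. Hence
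$$
\hat g(\chi,t):=\frac1{\varphi(q)}\sum_b\overline\chi(b)\int_\R g(b,x)e^{-itx}dx\ll\frac V{|t|}.
$$
The corresponding transform of $g^*$ is $\hat g(\chi,t)\sum_mc(m)\chi(m)m^{it}$. By Plancherel's theorem and Lemma \ref{weights},
$$
\frac1{\varphi(q)}\sum_b\int_\R|g^*(b,x)|^2dx\ll M^{15/8}+qM^2V^2\exp(-\log^2M)\ll M^{15/8}.
$$
Each function $|g^*(b,\cdot)|^2$ is at most $M^2$ and is piecewise constant with $O(MV)$ jumps. Comparing the sum over each class $n\equiv b\pmod q$ with an integral, we obtain
$$
\Sigma\ll YM^{15/8}+qM^3V+YM\ll YM^{15/8}.
$$
This contradicts \eqref{orbit}.
\end{proof}

\section{Proof of Theorem \ref{local}}\label{pflocal}

Put $J=\lceil20/\eps\rceil$, $\delta=\eps/8$ and $M=h^{1/(J+1)}$, so that $X\le M^{O(1)}$. Let $b_0$ be the restriction of $\lambda$ to $[X/(4M)^J,4X/M^J]$. For $1\le j\le J$ let $b_j=c*b_{j-1}$, the Dirichlet convolution with the function of Lemma \ref{weights}. Then $b_j$ is supported on $n\asymp XM^{j-J}$, and $b_j(n)\ll1$ by \eqref{div}. The sums
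$$
V_j(u,\alpha)=\sum_{n\in W(u)}b_j(n)e(n\alpha)
$$
have $O(M^{j+1})$ non-zero terms and satisfy $V_{j+1}=\cU V_j$.

To obtain step functions, put $D=\lceil X^3\rceil$, $G_0(u,\alpha)=V_0(u,\lfloor D\alpha\rfloor/D)$ and $G_j=\cU^jG_0$. For $j\le J$ these have order $M^K$, with $K$ depending only on $\theta$ and $\eps$. Each $G_j$ vanishes unless $u$ lies in an interval of length $O(1)$, and
\begin{equation}\label{Gj}
G_j-V_j\ll X^{-1},\qquad \int_\T|G_j(u,\alpha)|^2d\alpha\ll M^{j+1}.
\end{equation}
Let $\gamma$ be given by Lemma \ref{large}, and put $\Lambda_j=M^{5+j(1/2+2\delta)}$. Note that $\Lambda_J\le h^{1/2+\eps/2}$.

\begin{lemma}\label{flat}
For $0\le j\le J$ we have
$$
E_j:=\int_{|G_j|>\Lambda_j}|G_j|^2\ll M^{j+1-\gamma}\log^2M .
$$
\end{lemma}
\begin{proof}
Since $G_0\ll M$, we have $E_0=0$. Assume the bound for some $j<J$, and write
$$
G_j=G^++\sum_vG^{(v)}+G^- .
$$
Here $G^+$ is the restriction of $G_j$ to $\{|G_j|>\Lambda_j\}$. The parameter $v$ runs over the numbers $2^{-i}\Lambda_j\ge\Lambda_j/M$ with $i\ge0$, and $G^{(v)}$ is the restriction to $B_v=\{v/2<|G_j|\le v\}$. Thus $|G^-|\le\Lambda_j/M$ and $|\cU G^-|\le\Lambda_j$.

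By \eqref{Gj}, the supports of $G^+$ and $G^{(v)}$ have fibres of measure $O(M^{-7})$. So \eqref{ls2} gives $\|\cU G^+\|_2^2\ll ME_j$. By Lemma \ref{large} applied to $G^{(v)}/v$, the function $\cU G^{(v)}$ is the sum of one bounded by $vM^{1/2+\delta}$ and one whose squared $L_2$ norm is at most $M^{1-\gamma}v^2|B_v|\ll M^{j+2-\gamma}$.

Adding the $O(\log M)$ pieces, we get $G_{j+1}=F_1+F_2$ with
$$
|F_1|\le3\Lambda_jM^{1/2+\delta}\le\tfrac12\Lambda_{j+1},\qquad\|F_2\|_2^2\ll M^{j+2-\gamma}\log^2M .
$$
Where $|G_{j+1}|>\Lambda_{j+1}$ we have $|G_{j+1}|\le2|F_2|$, and the induction is complete.
\end{proof}

Let $B(u)$ be the number of $n\in W(u)$ divisible by the square of a prime $p>\sqrt M$. Its integral over $[\log X,\log2X]$ is $O(hM^{-1/2})$. By this and Lemma \ref{flat}, all $u\in[\log X,\log 2X]$ outside a set of measure $O(M^{-\gamma/3})$ satisfy
\begin{equation}\label{goodu}
B(u)\le hM^{-1/4},\qquad\int_{\{\alpha:\,|G_J(u,\alpha)|>\Lambda_J\}}|G_J(u,\alpha)|^2d\alpha\le hM^{-\gamma/2}.
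\end{equation}
This measure is at most $X^{-\kappa}$ for a suitable $\kappa>0$.

Fix $u$ satisfying \eqref{goodu}. Let $I$ and $d$ be as in Theorem \ref{local}, and let $S(\alpha)$ be the exponential sum there. Since $\|S\|_2^2\ll h$, \eqref{Gj} and \eqref{goodu} give
\begin{equation}\label{upper}
\Gamma:=\sum_{\substack{n\in W(u)\\(n,d)=1}}f(n)b_J(n)=\int_\T S(\alpha)\overline{V_J(u,\alpha)}\,d\alpha\le\Lambda_J\|S\|_1+O(hM^{-\gamma/4}).
\end{equation}

It remains to bound $\Gamma$ from below. For $n\in W(u)\subset(X,4X]$ we have
$$
b_J(n)=\lambda(n)\sum_{m_1\cdots m_J\mid n}|c(m_1)\cdots c(m_J)|,
$$
and $f(n)\lambda(n)\ge\mu^2(n)$. We keep only the tuples for which $m=m_1\cdots m_J$ is squarefree and coprime to $d$. When the $m_i$ are chosen in turn, this excludes $O(\sqrt M)$ values of each. So the sum of $|c(m_1)\cdots c(m_J)|/m$ over these tuples is $\gg(\log M)^{-2J}$.

For such a tuple, the interval $W(u)/m$ has length $y\ge h/m\gg M$. The number of integers $r$ in it that are coprime to $dm$, and not divisible by $p^2$ for any $p\le\sqrt M$, is at least
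$$
y\Big(1-\sum_p\frac1{p^2}-\frac1{10}-o(1)\Big)-O(\sqrt M)\ge\frac y3 .
$$
For these $r$, the number $n=mr$ is coprime to $d$, and it is squarefree unless it is counted by $B(u)$. Since $b_J(n)\ll1$, \eqref{goodu} now gives $\Gamma\gg h(\log M)^{-2J}$. Comparing with \eqref{upper}, we find that
$$
\|S\|_1\gg h^{1/2-\eps/2}(\log M)^{-2J}.
$$
For large $X$ this proves Theorem \ref{local}. \qed

\section{Proof of Theorem \ref{almost}}\label{pfalmost}

Theorem \ref{local} with $d=1$ already gives a power saving for the number of exceptions. To make the saving explicit we use \eqref{restrict} once more.

We may assume that $X$ is large. Let $\cS$ be the union of the intervals $[\log N,\log(N+1))$ over the integers $N\in[X,2X]$ with $\cI_f(N,H)<H^{1/2-\eps}$, and let $\sigma$ be its measure. The number of such $N$ is $\asymp\sigma X$.

Put $D=H^{4\eps/3}$. Apply Theorem \ref{local}, with $\theta/4$ and $\eps/4$ in place of $\theta$ and $\eps$, to each of the three pairs
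$$
X'\in\Big\{\frac X{2D},\frac XD,\frac{2X}D\Big\},\qquad h'=\frac{X'H}{6X}.
$$
They all give the same intervals $W(u)$. Since $X'\gg X^{1/3}$, the union $\mathcal E$ of the three exceptional sets has measure $O(X^{-\kappa/3})$.

We claim that $u-\log p\in\mathcal E$ for every $u\in\cS$ and every prime $p\in[D,2D]$. Indeed, $u-\log p$ lies in one of the intervals $[\log X',\log2X']$, and $p\le X'^2$. With $N=\lfloor e^u\rfloor$, the interval $\{x:|px-N|<H\}$ contains $W(u-\log p)$ and has length at most $24h'$. If the claim failed, then \eqref{restrict} with $d=p$ would give
$$
\cI_f(N,H)\ge(h')^{1/2-\eps/4}\gg H^{1/2-11\eps/12},
$$
contrary to the definition of $\cS$.

Let $w$ be as in the proof of Lemma \ref{weights}. By the claim, the function
$$
\Phi(u)=\sum_p(\log p)\,w(p/D)\,\1_\cS(u+\log p)
$$
is supported in $\mathcal E$, and $\int\Phi\gg\sigma D$. The Fourier transform of $\1_\cS$ at $t$ is $O(\sigma\min(1,X/|t|))$. So Plancherel's theorem and \eqref{primes} give
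$$
\int_\R\Phi^2\ll\sigma^2D^2+\sigma D^{7/4}\log^2X .
$$
By the Cauchy--Schwarz inequality,
$$
\sigma^2D^2\ll X^{-\kappa/3}\big(\sigma^2D^2+\sigma D^{7/4}\log^2X\big).
$$
Hence $\sigma\ll D^{-1/4}=H^{-\eps/3}$, which proves Theorem \ref{almost}. \qed

\end{document}
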